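\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\usepackage[letterpaper,margin=1in]{geometry}
\parskip\smallskipamount
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\cb}{\mathcal{B}}
\newcommand{\ci}{\mathcal{I}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\ck}{\mathcal{K}}
\newcommand{\vep}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Ai}{Ai}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{\bf Remark}
\numberwithin{equation}{section}

\title[A strong invariance principle for last passage percolation]{A strong invariance principle for last passage percolation and applications to laws of iterated logarithm}
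\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Exponential last passage percolation (LPP) on $\Z^2$ converges in law, under KPZ scaling, to the directed landscape. The known proofs give no rate, and convergence in law does not describe one realisation across scales. We couple the exponential weights with a single directed landscape so that, almost surely for all large $N$, the centred passage times at scale $N$ agree with the landscape up to an error $N^{1/3-\gamma}$, uniformly in both endpoints. Here $\gamma>0$ is an absolute constant. This is the KPZ counterpart of Strassen's strong invariance principle. On the way we obtain polynomial rates of convergence to the Airy sheet for exponential and Brownian LPP. The proof combines a deterministic inequality between passage times in a square and in a thin rectangle with a tail estimate for an interior eigenvalue of a spiked Laguerre ensemble.

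As an application we prove a functional law of iterated logarithm for exponential LPP, which identifies all almost sure limit points of the rescaled field of passage times from non-negative times.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statements of main results}

The law of iterated logarithm (LIL) for a random walk can be proved directly from sharp tail estimates. Strassen \cite{S64} gave a different explanation. One realisation of the walk can be placed next to one Brownian path, with an error smaller than the fluctuations at all large scales simultaneously. Almost sure statements about the walk then become statements about an exactly scale invariant object. This led to the functional LIL, and later to the Koml\'os-Major-Tusn\'ady (KMT) theorem \cite{KMT}.

In the Kardar-Parisi-Zhang (KPZ) universality class, the first of these two approaches has been completed. For exponential last passage percolation (LPP), Ledoux \cite{L18} found the correct scalings. Basu, Ganguly, Hegde and Krishnapur \cite{BGHK} showed that the $\liminf$ is non-degenerate. Baslingker, Basu, Bhattacharjee and Krishnapur \cite{BBBK} determined both constants from optimal tail estimates for Laguerre $\beta$-ensembles.

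This paper carries out the second approach. The role of Brownian motion is played by the directed landscape of Dauvergne, Ortmann and Vir\'ag \cite{DOV}. What was missing is a quantitative form of the convergence to the landscape. We prove a polynomial rate (Theorem \ref{t:rate}) and use it to build one coupling that works at all scales (Theorem \ref{t:sip}). We then deduce the functional LIL (Theorem \ref{t:strassen}).

\subsection{Strong approximation by the directed landscape}
Let $\{\omega_v\}_{v\in\Z^2}$ be i.i.d.\ Exp(1) variables. The first coordinate of a site is its \emph{column} and the second is its \emph{row}. For $p\le q$, let $T_{p,q}$ be the largest total weight of an up-right path from $p$ to $q$, endpoints included. Write $T_n=T_{(0,0),(n,n)}$. For $p_1\le q_1$ and $p_2<q_2$ put
\[
D(p,q)=2^{-4/3}\big(T_{p+(0,1),\,q}-2(q_1-p_1)-2(q_2-p_2)\big),\qquad \hat p=\big(2^{-5/3}(p_1-p_2),\,p_2\big).
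\]
The shift by $(0,1)$ makes $D$ exactly super-additive: $D(p,r)\ge D(p,q)+D(q,r)$.

The \emph{directed landscape} $\cl$ is a random continuous function on $\R^4_\uparrow=\{(x,s;y,t):s<t\}$. It has independent increments over disjoint time intervals and satisfies
\[
\cl(x,r;y,t)=\max_z\big(\cl(x,r;z,s)+\cl(z,s;y,t)\big)\qquad(r<s<t).
\]
The function $\cs(x,y)=\cl(x,0;y,1)$ is the \emph{Airy sheet}, and $\cl(x,s;y,s+\tau)$ has the law of $\tau^{1/3}\cs(x\tau^{-2/3},y\tau^{-2/3})$ as a function of $(x,y)$. Each $\cs(x,y)+(x-y)^2$ has the GUE Tracy-Widom law, whose mean we denote by $\mu$.

The prelimiting sheet of exponential LPP is
\[
\cs_n(x,y)=n^{-1/3}D\big((\lfloor 2^{5/3}n^{2/3}x\rfloor,0),\,(n+\lfloor 2^{5/3}n^{2/3}y\rfloor,n)\big).
\]
For independent two-sided standard Brownian motions $W_1,\dots,W_K$, the Brownian passage time and its sheet are
\begin{align*}
M_K(s,t)&=\max_{s=s_K\le\dots\le s_0=t}\ \sum_{j=1}^K\big(W_j(s_{j-1})-W_j(s_j)\big),\\
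\cb_K(x,y)&=K^{1/6}\Big(M_K\big(2xK^{-1/3},1+2yK^{-1/3}\big)-2\sqrt K-2(y-x)K^{1/6}\Big).
\end{align*}

We recall what is known. Brownian LPP converges to $\cl$ by \cite{DOV}. Exponential LPP converges to $\cl$ by \cite{DV21}; in particular $\cs_n\to\cs$ in law, uniformly on compact sets. Another route to such theorems is the characterisation of $\cl$ in \cite{DZ24}. All these proofs identify subsequential limits and give no rate. Rates are known for one-point laws \cite{EK,JM}, but these come from determinantal formulas that are not available for the sheet. The closest work to ours is by Dauvergne and Vir\'ag \cite{DV24}. They build Brownian LPP from multi-path Busemann functions of $\cl$, and show that it converges to $\cl$ in probability in this coupling. We know of no earlier rate of convergence to the Airy sheet or to the landscape.

For $\gamma>0$, let $\cp_N(\gamma)$ be the set of pairs $(p,q)$ of lattice points with
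\[
|p_2|,|q_2|\le N,\qquad |p_1-p_2|,\,|q_1-q_2|\le N^{2/3+\gamma},\qquad q_2-p_2\ge N^{1-\gamma}.
\]
After KPZ scaling these sets exhaust the part of $\R^4_\uparrow$ with times in $[-1,1]$.

\begin{theorem}\label{t:sip}
There is an absolute constant $\gamma>0$ and a coupling of $\{\omega_v\}_{v\in\Z^2}$ with a directed landscape $\cl$ such that, for all large $N_0$,
\[
\P\Big(\max_{(p,q)\in\cp_N(\gamma)}\big|D(p,q)-\cl(\hat p;\hat q)\big|\le N^{1/3-\gamma}\ \text{ for all }N\ge N_0\Big)\ge 1-N_0^{-\gamma}.
\]
In particular, almost surely the bound holds for all large $N$.
\end{theorem}

The main step is the following rate of convergence.

\begin{theorem}\label{t:rate}
There is a constant $C$ such that the following hold for all large $n$ and $K$.
\begin{enumerate}[label=(\roman*),font=\normalfont]
\item There is a coupling in which $\E|\cs_n(x,y)-\cs(x,y)|\le Cn^{-1/80}$ for all $|x|,|y|\le n^{1/50}$.
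\item There is a coupling in which $\E|\cb_K(x,y)-\cs(x,y)|\le CK^{-1/20}$ for all $|x|,|y|\le K^{1/12}$.
\end{enumerate}
\end{theorem}

\begin{remark}
The exponents are not optimised, and the value of $\gamma$ that we obtain is tiny. The optimal error is left open. We treat only the diagonal direction.
\end{remark}

\begin{remark}
We show directly that $(\cs_{2^ln})_{l\ge0}$ is a Cauchy sequence for a coupling distance. The result of \cite{DV21} is used only to name the limit. So the argument also gives a proof that the finite dimensional laws of the sheet converge which does not use the Airy line ensemble.
\end{remark}

\subsection{Application: Laws of iterated logarithm in exponential LPP}
By \cite[Theorem 1.7]{BBBK}, almost surely
\begin{equation}\label{e:lil}
\limsup_{n\to\infty}\frac{T_n-4n}{2^{4/3}n^{1/3}(\log\log n)^{2/3}}=\Big(\frac34\Big)^{2/3},\qquad
\liminf_{n\to\infty}\frac{T_n-4n}{2^{4/3}n^{1/3}(\log\log n)^{1/3}}=-12^{1/3}.
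\end{equation}
LILs for the limiting objects have been studied separately; see for example \cite{DGL}. Theorem \ref{t:sip} shows that the lattice question and the continuum question are the same, to polynomial accuracy.

\begin{corollary}\label{c:diag}
In the coupling of Theorem \ref{t:sip}, almost surely
\[
T_{\lfloor t\rfloor}=4t+2^{4/3}\cl(0,0;0,t)+O(t^{1/3-\gamma})\qquad\text{as }t\to\infty.
\]
In particular, by \eqref{e:lil}, $\liminf_{t\to\infty}\cl(0,0;0,t)/(t\log\log t)^{1/3}=-12^{1/3}$ almost surely.
\end{corollary}

In the other direction, results about $\cl$ now give almost sure results on the lattice. Das, Dauvergne and Vir\'ag \cite[Theorem 1.1]{DDV} proved that
\begin{equation}\label{e:Leps}
\cl_\vep(x,s;y,t)=\vep\,\cl(x/\sqrt\vep,s;y/\sqrt\vep,t)
\end{equation}
satisfies a large deviation principle as $\vep\to0$, at speed $\vep^{-3/2}$, with a good rate function $I$. We use it in $C(\R^4_\uparrow)$ with uniform convergence on compact sets, a weaker topology than theirs. The rate function is explicit. A function of finite rate is obtained from $-(x-y)^2/(t-s)$ by planting weight with densities $\rho_i$ along countably many paths, at cost $\frac43\sum_i\int\rho_i^{3/2}\,dt$.

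Write $\ell_n=\log\log n$ and $(x,s)_n=\big(\lfloor ns\rfloor+\lfloor 2^{5/3}n^{2/3}\ell_n^{1/3}x\rfloor,\lfloor ns\rfloor\big)$. Define
\[
e_n(x,s;y,t)=n^{-1/3}\ell_n^{-2/3}D\big((x,s)_n,(y,t)_n\big),\qquad 0\le s<t .
\]
On any compact set this is defined for all large $n$.

\begin{theorem}\label{t:strassen}
Almost surely, every subsequence of $(e_n)$ has a further subsequence that converges uniformly on compact subsets of $\{0\le s<t\}$, and the set of all limits is
\[
\big\{\,e|_{\{0\le s<t\}}:\ I(e)\le1\,\big\}.
\]
\end{theorem}

The $\limsup$ in \eqref{e:lil} corresponds to evaluation at $(0,0;0,1)$, where the value $a\ge0$ costs $\frac43a^{3/2}$. Theorem \ref{t:strassen} gives the joint almost sure behaviour of all the passage times at once.

\subsection{Outline of the proofs}
We compare an Exp(1) environment of $n$ rows with a much thinner environment of $K$ rows. Thin rectangles are close to Brownian LPP by the KMT theorem, as in \cite{BS,BM}.

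\subsubsection{\textbf{Exchanging rows}}
We place rows of Exp($b$) weights, with $b$ slightly above $1/2$, below the $n$ given rows. A local queueing map moves them to the top. By Burke's property they arrive there as i.i.d.\ rows again, and these form the thin environment. This is a discrete version of the coupling in \cite{DV24}; such multi-line queues also appear in \cite{FS}. We prove a deterministic inequality. The passage time across the $n$ rows is at most a passage time in the thin environment plus a remainder, and the remainder is an entry of an RSK shape.

\subsubsection{\textbf{Upper bounds for the remainder}}
The remainder has the law of the $(j+1)$-th eigenvalue of a Laguerre ensemble with $j$ spikes. The spikes create a gap above this eigenvalue and reduce its fluctuations. We tune $b$ so that the gap nearly closes when $j$ is near $K$. There the fluctuations are smaller than $n^{1/3}$ by a power of $K$. We need only the right tail, which we get from a contour integral.

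\subsubsection{\textbf{Lower bounds}}
The first two steps bound $\cs_n$ above by $\cb_K$ plus a small error. The two sheets have nearly the same mean, so they are close in $L^1$. This device is familiar from proofs of slow decorrelation \cite{CFP}. The same $\cb_K$ is close to both $\cs_n$ and $\cs_{2n}$, which gives Theorem \ref{t:rate}.

\subsubsection{\textbf{All scales and the LILs}}
We apply Theorem \ref{t:rate} independently in time blocks of polynomially growing length. Super-additivity gives one inequality between $D$ and $\cl$, and the means give the other. Theorem \ref{t:strassen} then follows from \cite{DDV} by Strassen's argument.

\subsection*{Organisation of this paper}
The eigenvalue estimate is proved in Section \ref{s:tail} and the deterministic inequality in Section \ref{s:ineq}. We prove Theorem \ref{t:rate} in Section \ref{s:rate}, Theorem \ref{t:sip} in Section \ref{s:sip}, and the LILs in Section \ref{s:lil}. Section \ref{s:mean} contains the proof of an estimate on expected passage times that is used in Sections \ref{s:rate} and \ref{s:sip}.

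Throughout, $C$ and the constants in $O(\cdot)$ are positive, may change from line to line, and do not depend on $K$, $n$ or $N$. An event holds \emph{with overwhelming probability} if its complement has probability smaller than every negative power of the large parameter ($K$ or $N$), uniformly in the other parameters. This property is preserved by polynomially many intersections.

\section{Upper bounds for right tails in spiked Laguerre ensembles}\label{s:tail}

Fix a large integer $K$ and an integer $n$ with $K^4\le n\le K^5$. In this section and in Section \ref{s:rate} we use the parameters
\begin{equation}\label{e:par}
\begin{gathered}
\theta=K^{1/3},\qquad \sigma=n^{1/3},\qquad d=2^{-4/3}\theta/\sigma,\qquad b=\tfrac12+d,\\
\vep=\theta^{-1/2},\qquad k=\lfloor(1-\vep)K\rfloor,\qquad M=\theta^{0.28},\qquad \ci=\big[\tfrac12-\tfrac{2M}\sigma,\tfrac12+\tfrac{2M}\sigma\big].
\end{gathered}
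\end{equation}
Thus $K=16nd^3$ and $\sigma\ge\theta^4$.

The \emph{RSK shape} $\lambda_1\ge\lambda_2\ge\cdots$ of a non-negative rectangular array is defined as follows. The sum $\lambda_1+\dots+\lambda_l$ is the largest weight of $l$ disjoint up-right paths from the first $l$ sites of the bottom row to the last $l$ sites of the top row.

Let $\lambda_l(m,j)$ be the shape of an array with $n$ rows and independent entries, having $j$ columns of Exp($1-b$) weights followed by $m$ columns of Exp(1) weights. We use two known facts \cite{J00,BBP,BP,DW}. First, this shape has the law of the non-zero eigenvalues of $XX^*$, where $X$ has independent centred complex Gaussian entries whose variances are the means of the weights. Second, it is a determinantal process on $(0,\infty)$ with kernel
\begin{equation}\label{e:kernel}
\mathsf K(u,v)=\frac1{(2\pi i)^2}\oint\!\!\oint e^{vz-uw}\,\frac{\Phi(w)}{\Phi(z)}\,\frac{dz\,dw}{z-w},\qquad \Phi(w)=\frac{w^m(b-w)^j}{(1-w)^n}.
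\end{equation}
The $w$ contour encircles $1$ and the $z$ contour encircles the zeros of $\Phi$. Both are positively oriented, and each lies outside the other.

For $c\in\ci$, $0\le j\le K$ and $|m-n|\le2\theta\sigma^2$, define
\begin{align*}
u(c;m,j)&=\frac mc+\frac n{1-c}-\frac j{b-c},\\
m(c;j)&=c^2\Big(\frac n{(1-c)^2}-\frac j{(b-c)^2}\Big),\\
t(c;m,j)&=\frac m{c^3}+\frac n{(1-c)^3}-\frac j{(b-c)^3}.
\end{align*}
Since $K/(4d^2)=2^{2/3}\theta\sigma^2$, the number $m(c;j)$ lies in the stated range of $m$. Differentiation gives
\begin{equation}\label{e:der}
\partial_cu=\frac{m(c;j)-m}{c^2},\qquad \partial_c^2u=2t,\qquad \partial_cm(c;j)=2c^2\,t\big(c;m(c;j),j\big).
\end{equation}
Also $b-c=d(1+O(M/\theta))$, so
\begin{equation}\label{e:t}
t(c;m,j)=16n\Big(1-\frac jK+O(M/\theta)\Big).
\end{equation}
As $M/\theta=o(\vep)$, we have $8\vep n\le t\le Cn$ for all $j\le k$, and $t=(16+o(1))\vep n$ for $j=k$.

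\begin{proposition}\label{p:tail}
Let $c\in\ci$ and $0\le j\le k$. Let $m$ be an integer with $|m-n|\le2\theta\sigma^2$ and $m\le m(c;j)$. Then, with overwhelming probability,
\[
\lambda_{j+1}(m,j)\le u(c;m,j)+\theta^{0.01}\,t(c;m,j)^{1/3}.
\]
\end{proposition}

For a fixed index and no spikes, optimal right tail estimates were obtained in \cite{BBBK,B26}. Here the index and the number of spikes grow with $n$.

\begin{proof}
Put $t=t(c;m,j)$, $\delta=b-c$, $\eta=t^{-1/3}$ and $s_0=\theta^{0.01}/\eta$. For $0\le l\le j$ let $\rho_l(u)=\mathsf K(u,u)$ be the intensity of the ensemble with $l$ spikes, and let $u_l=u(c;m,l)$. We will show that
\begin{equation}\label{e:intensity}
\rho_l(u_l+s)\le C\sigma\big(e^{-s\eta/2}+\mathbf 1_{l\ge1}\,e^{-\theta^{0.7}/2}\big)
\end{equation}
for all $s\ge s_0$ if $l=0$, and for $s_0\le s\le s_0+1/\delta$ if $l\ge1$.

This implies the proposition. Removing one column of $X$ is a rank one change of $XX^*$. So by interlacing, $\lambda_{l+1}(m,l)$ is stochastically dominated by $\lambda_l(m,l-1)$. Since $u_{l-1}=u_l+1/\delta$,
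\[
\P\big(\lambda_{l+1}(m,l)>u_l+s_0\big)\le\P\big(\lambda_l(m,l-1)>u_{l-1}+s_0\big)+\int_{s_0}^{s_0+1/\delta}\rho_l(u_l+s)\,ds .
\]
Also $\P(\lambda_1(m,0)>u_0+s_0)\le\int_{s_0}^\infty\rho_0(u_0+s)\,ds$. Summing over $l$ and using \eqref{e:intensity} gives the claim.

To prove \eqref{e:intensity}, let $u=u_l+s$ and $f(z)=m\log z+l\log(b-z)-n\log(1-z)-uz$. Then $f'(c)=-s$. Write $q=f''(c)$ and $t_l=t(c;m,l)$. The assumption $m\le m(c;j)$ gives
\begin{equation}\label{e:q}
q\ge(j-l)/\delta^2\ge0,\qquad t_l=t+(j-l)/\delta^3 .
\end{equation}
With $\zeta=z-c$ and $\mathsf r(x)=\log(1-x)+x+x^2/2+x^3/3$, we have for $|\zeta|\le2\delta$
\begin{equation}\label{e:exp}
f(z)-f(c)=-s\zeta+\tfrac12q\zeta^2+\tfrac13t_l\zeta^3+l\,\mathsf r(\zeta/\delta)+O(n|\zeta|^4).
\end{equation}
We choose three contours.

\emph{The $w$ contour.} Let $\Gamma$ be the circle $|w-1|=1-c$. On $\Gamma$, both $|w|^2$ and $|b-w|^2$ are affine in $\Re w$. So $\Re f$ is a concave function of $\Re w$. Its derivative at the leftmost point $c$ is
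\[
\frac m{c^2}+\frac{l(1-b)}{\delta^2}-u=-s-(1-c)q<0 .
\]
Hence $\Re f\le f(c)$ on $\Gamma$.

\emph{The $z$ contour around $0$.} Let $\Gamma_0$ consist of the rays $\{\arg\zeta=\pm5\pi/6,\ |\zeta|\ge\eta\}$ and the short arc of $|\zeta|=\eta$ joining them. We claim that
\begin{equation}\label{e:G0}
\Re f(z)-f(c)\ge\tfrac{\sqrt3}2s|\zeta|-1\qquad\text{on }\Gamma_0.
\end{equation}
On the arc we use \eqref{e:exp}. Note that $\eta\le C\theta^{1/6}/\sigma=o(\delta)$. By \eqref{e:q}, the quadratic and cubic terms contribute at least
\[
(j-l)\Big(\frac{\eta^2}{4\delta^2}-\frac{\eta^3}{3\delta^3}\Big)-\frac13\ge-\frac13 .
\]
The last two terms of \eqref{e:exp} are $O(K\eta^4/\delta^4+n\eta^4)=O(\theta^{-1/3})$. This gives \eqref{e:G0} on the arc.

On the rays we use an exact formula. Put $\alpha_0=m/c^2$, $\alpha_b=l/\delta^2$ and $\alpha_1=n/(1-c)^2$, so that $\alpha_1=\alpha_0+\alpha_b+q$. Then
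\[
f'(z)=-s+q\zeta+\zeta^2\Big(\frac{\alpha_0}z-\frac{\alpha_b}{b-z}+\frac{\alpha_1}{1-z}\Big).
\]
For $\zeta=re^{\pm5\pi i/6}$ this gives
\[
\frac{d}{dr}\Re f=\frac{\sqrt3}2s+\frac{qr}2+\frac{r^3}2\Big(\frac{\alpha_0}{|z|^2}+\frac{\alpha_b}{|b-z|^2}-\frac{\alpha_1}{|1-z|^2}\Big).
\]
On the rays $|1-z|\ge r$ and $|1-z|\ge|b-z|$. So the right side is at least
\[
\tfrac{\sqrt3}2s+\tfrac12r^3\alpha_0\big(|z|^{-2}-|1-z|^{-2}\big).
\]
The last term is negative only if $\Re z>1/2$. In that case $r\le3M/\sigma$ and the term is $O(nM^4/\sigma^4)$. Integrating from $r=0$, the total loss is $O(M^5/\sigma^2)=o(1)$. This proves \eqref{e:G0}.

\emph{The $z$ contour around $b$, for $l\ge1$.} Put $\eta'=\theta^{0.4}/\sigma$. Let $\Gamma_b$ be the boundary of the region $\{\eta'\le|\zeta|\le2\delta,\ |\arg\zeta|\le\pi/8\}$. On $\Gamma_b$ we have $\Re\zeta^2\ge0$ and $\Re(t_l\zeta^3/3)\ge\frac89\vep n|\zeta|^3$. Since $s\le C\theta^{0.01}\sigma$, both $s|\zeta|$ and $n|\zeta|^4$ are $o(\vep n|\zeta|^3)$.

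It remains to bound $l\,\mathsf r(\zeta/\delta)$ on each piece of $\Gamma_b$.
\begin{itemize}
\item On the inner arc it is $O(n|\zeta|^4/\delta)=O(\theta^{-0.1}\vep n|\zeta|^3)$.
\item On the two segments its real part is non-negative, because
\[
\frac d{dx}\Re\mathsf r(xe^{\pm i\pi/8})=\frac{x^4\cos(3\pi/8)}{|1-xe^{i\pi/8}|^2}\ge0 .
\]
\item On the outer arc each of the four terms of $\mathsf r$ has non-negative real part.
\end{itemize}
Therefore $\Re f(z)-f(c)\ge\frac12\vep n\eta'^3=\frac12\theta^{0.7}$ on $\Gamma_b$.

Now take $v=u$ in \eqref{e:kernel}. Deform the $z$ contour to $\Gamma_0\cup\Gamma_b$, or to $\Gamma_0$ alone if $l=0$. This is allowed because $e^{uz}$ decays exponentially to the left of $\Gamma_0$. Then enlarge the $w$ contour to $\Gamma$. For $z\in\Gamma_b$ we cross the pole $w=z$. Its residue is a constant, which integrates to zero over the closed curve $\Gamma_b$. On the final contours $|z-w|\ge1/(C\sigma)$. The three bounds above now give \eqref{e:intensity}.
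\end{proof}

\section{A comparison inequality for passage times}\label{s:ineq}

This section is deterministic. Let $n>k\ge1$. We are given numbers
\[
\omega_{x,i}\ge0,\qquad I_{x,j}\in\R,\qquad J_{i,j}\ge0\qquad(x\ge1,\ 1\le i\le n,\ 1\le j\le k).
\]
Consider the queueing map
\[
\Psi(I,J,\omega)=\big(\omega+(I-J)^+,\ \omega+(J-I)^+,\ \min(I,J)\big).
\]
Starting from $\omega^0_{x,i}=\omega_{x,i}$, $I^j_{x,0}=I_{x,j}$ and $J^j_{0,i}=J_{i,j}$, define
\begin{equation}\label{e:rec}
\big(I^j_{x,i},\,J^j_{x,i},\,\omega^j_{x,i}\big)=\Psi\big(I^j_{x,i-1},\,J^j_{x-1,i},\,\omega^{j-1}_{x,i}\big),\qquad B_{x,j}=I^j_{x,n}.
\end{equation}
We call $B_{\cdot,j}$ \emph{line} $j$, and we draw line $1$ on top. We use three families of passage times.
\begin{itemize}
\item $G(y)$ is the passage time in $\omega$ from $(1,1)$ to $(y,n)$.
\item $H(z,j;y)$ is the passage time in $B$ from column $z$ of line $j$ to column $y$ of line $1$. We set $H(y,0;y)=0$.
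\item $F_j(z)$ is the entry $\lambda_{j+1}$ of the RSK shape of the array with columns
\[
J_{\cdot,j},\dots,J_{\cdot,1},\ \omega_{1,\cdot},\dots,\omega_{z,\cdot}\,.
\]
\end{itemize}

\begin{proposition}\label{p:ineq}
For every $y\ge1$ there are integers $1\le z_k\le\dots\le z_1\le z_0=y$ with the following properties.
\begin{enumerate}[label=(\roman*),font=\normalfont]
\item If $0\le j\le k$ and $z_j>k$, then $G(y)\le F_j(z_j)+H(z_j,j;y)$.
\item If $1\le j\le k$, $z_j\le z<z_{j-1}$ and $z>k$, then $G(y)\le F_{j-1}(z)+H(z+1,j;y)$.
\end{enumerate}
\end{proposition}

The proof uses planar networks, in the spirit of the tropical RSK calculus of Noumi and Yamada \cite{NY}. A \emph{network} is a weighted acyclic directed graph with marked entrances and exits. Take a set of entrances and a set of exits of the same size. Their \emph{passage value} is the largest weight of a family of vertex-disjoint paths joining them, or $-\infty$ if there is none. Two networks are \emph{equivalent} if all their passage values agree. Replacing part of a network by an equivalent part gives an equivalent network.

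Our networks have $n+k$ horizontal levels, directed to the right and numbered from the bottom. They are built from two kinds of pieces.
\begin{itemize}
\item A \emph{column} has one weighted vertex on each level, with upward edges between consecutive vertices. It has an entrance at the bottom and an exit at the top.
\item A \emph{switch} with parameter $J$ has one vertex on each of two adjacent levels. An edge of weight $-J$ goes from the upper vertex to the lower one.
\end{itemize}
All other weights are zero.

\begin{lemma}\label{l:local}
Let $(I',J',\omega')=\Psi(I,J,\omega)$. On two levels, the following networks are equivalent:
\begin{enumerate}[label=(\alph*),font=\normalfont]
\item a switch $J$, followed by a column with $I$ below $\omega$;
\item a column with $\omega'$ below $I'$, followed by a switch $J'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $I'+\omega'=I+\omega$ and $I'-J'=I-J$. In both networks the one-path values are
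\[
\begin{array}{c|cc}
&\text{lower exit}&\text{upper or top exit}\\\hline
\text{lower or bottom entrance}&I&I+\omega\\
\text{upper entrance}&I-J&\omega+(I-J)^+
\end{array}
\]
In (b) the first entry is $\omega'+(I'-J')^+$, which equals $I$. Two disjoint paths must use one entrance from each row of the table and one exit from each column. They then collect $I+\omega$ in both networks. Three disjoint paths do not exist.
\end{proof}

Let $\Sigma_x$ be the following sequence of switches. Read from right to left, they are indexed by
\[
(i,j)=(1,1),\dots,(n,1),\ (1,2),\dots,(n,2),\ \dots,\ (n,k).
\]
Switch $(i,j)$ joins levels $k-j+i$ and $k-j+i+1$ and has parameter $J^j_{x,i}$. Define two columns by listing their weights from the bottom:
\[
\mathsf C_x=(I_{x,k},\dots,I_{x,1},\omega_{x,1},\dots,\omega_{x,n}),\qquad
\mathsf C'_x=(\omega^k_{x,1},\dots,\omega^k_{x,n},B_{x,k},\dots,B_{x,1}).
\]
Move $\mathsf C_x$ to the left through $\Sigma_{x-1}$, one switch at a time. By Lemma \ref{l:local} and \eqref{e:rec}, $\Sigma_{x-1}\mathsf C_x$ is equivalent to $\mathsf C_x'\Sigma_x$. Hence
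\begin{equation}\label{e:equiv}
\Sigma_0\,\mathsf C_1\cdots\mathsf C_y\quad\text{is equivalent to}\quad\mathsf C'_1\cdots\mathsf C'_y\,\Sigma_y .
\end{equation}

The next lemma says that $\Sigma_0$ acts like extra columns of weights.

\begin{lemma}\label{l:dual}
Let $1\le j\le k$ and let $r\subset\{1,\dots,n\}$ have $j$ elements. Consider the passage value in $\Sigma_0$ from the top $j$ levels to the levels $k+i$, $i\in r$. It equals
\[
-\sum_{l\le j}\sum_{i\le n}J_{i,l}+A(r).
\]
Here $A(r)$ is the largest weight of $j$ disjoint up-right paths in the array with columns $J_{\cdot,j},\dots,J_{\cdot,1}$, starting at the $j$ sites of the bottom row and ending in the last column at the rows in $r$.
\end{lemma}

\begin{proof}
Number the paths in $\Sigma_0$ by $p=1,\dots,j$ from the top. Path $p$ first meets switch $(n,p)$, on its upper level. A path on the upper level of switch $(i,l)$ has two options.
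\begin{itemize}
\item It can descend and pay $J_{i,l}$. It then arrives on the upper level of switch $(i-1,l)$.
\item It can go straight. It then crosses switch $(i,l-1)$ on the lower level and arrives on the upper level of switch $(i-1,l-1)$. If $l=1$, it instead leaves $\Sigma_0$ on level $k+i$.
\end{itemize}
For $l\le p$, let $e_{p,l}$ be the value of $i$ at which path $p$ takes the second option at a switch $(i,l)$. Put $e_{p,p+1}=n+1$ and $e_{j+1,l}=1$. The families of disjoint paths that leave above level $k$ correspond exactly to the arrays satisfying
\[
e_{p+1,l+1}\le e_{p,l}<e_{p,l+1}\qquad(1\le l\le p\le j).
\]
Path $p$ pays $J_{i,l}$ for $e_{p,l}<i<e_{p,l+1}$. So the unpaid sites of column $J_{\cdot,l}$ form the disjoint intervals $[e_{p+1,l+1},e_{p,l}]$, $l\le p\le j$.

The lowest of these intervals starts in row $1$. Each of the others starts in the row where an interval of column $J_{\cdot,l+1}$ ends. So the intervals are the vertical segments of $j$ disjoint up-right paths, which end at the rows $e_{p,1}$. Every such family arises exactly once.
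\end{proof}

\begin{proof}[Proof of Proposition \ref{p:ineq}]
We also consider the \emph{modified} system, in which every $I_{x,j}$ is replaced by $-\Lambda$. Its quantities carry a superscript $\Lambda$. We take $\Lambda$ so large that each of the finitely many optimal families below uses as few vertices of weight $-\Lambda$ as possible.

For $v=(v_1<\dots<v_j)$, let $Z(v)$ be the passage value in \eqref{e:equiv} from the top $j$ levels on the left to the top exits of the columns $v_1,\dots,v_j$. For $v$ of length $j+1$, let $Z_+(v)$ be the passage value in which the bottom entrance of column $1$ is used as well. We set $Z(\emptyset)=0$.

\emph{Step 1: $H^\Lambda(z,j;y)\le H(z,j;y)$ for $1\le j<z\le y$.}
Take $v=(z-j,\dots,z-1)$ and $v'=(z-j+1,\dots,z-1,y)$, and look at the right side of \eqref{e:equiv}. A family ending at $v$ must cover lines $1,\dots,j$ up to column $z-1$. A family ending at $v'$ covers the same sites, and its last path then runs freely from column $z$ of line $j$. Hence
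\[
H(z,j;y)=Z(v')-Z(v),
\]
and the same holds in the modified system.

Now use the left side of \eqref{e:equiv}. Let $\pi$ be optimal for $Z^\Lambda(v')$ and $\pi'$ optimal for $Z(v)$. The family $\pi$ avoids the bottom $k$ levels of the columns.

Encode a family by the levels of its ordered paths in the gaps between consecutive pieces, using level $\infty$ once a path has exited at the top. The constraints on these levels are of two types:
\begin{itemize}
\item one coordinate is at most a non-decreasing function of another;
\item at a switch, the levels of one path before and after lie in the chain $\{(a,a)\}_a\cup\{(h+1,h)\}$.
\end{itemize}
Both types are preserved by coordinatewise maximum and minimum. The weight of a family is a sum of functions of single coordinates; for a column, use the partial sums of its weights. So $\pi\vee\pi'$ and $\pi\wedge\pi'$ are families with the same total weight as $\pi$ and $\pi'$, all weights being taken in the original system.

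The family $\pi\vee\pi'$ ends at $v$, and it avoids the bottom $k$ levels of the columns because $\pi$ does. The family $\pi\wedge\pi'$ ends at $v'$. Therefore $Z^\Lambda(v')+Z(v)\le Z^\Lambda(v)+Z(v')$, which is the claim.

\emph{Step 2: for $0\le j\le k<z$,}
\begin{equation}\label{e:F}
Z_+^\Lambda(z-j,\dots,z)-Z^\Lambda(z-j+1,\dots,z)=F_j(z)-k\Lambda .
\end{equation}
On the left side of \eqref{e:equiv}, the path from the bottom goes straight up to $\omega_{1,1}$ at cost $k\Lambda$. The other paths avoid the bottom $k$ levels of the columns. By Lemma \ref{l:dual}, the two terms in \eqref{e:F} are therefore
\[
\lambda_1+\dots+\lambda_{j+1}-k\Lambda\qquad\text{and}\qquad\lambda_1+\dots+\lambda_j,
\]
up to the same additive constant. Here $\lambda$ is the shape in the definition of $F_j(z)$. This proves \eqref{e:F}.

On the right side of \eqref{e:equiv}, both families in \eqref{e:F} cover lines $1,\dots,j$ up to column $z$, and the extra path enters line $j$ at column $z$. So in the modified right side, $F_j(z)-k\Lambda$ is the passage time from the bottom of column $1$ to the vertex of column $z$ just below line $j$. For $j=0$ this means the top vertex of column $z$.

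\emph{Step 3.} Take a geodesic in the modified right side from the bottom of column $1$ to the top of column $y$. Its weight is $G(y)-k\Lambda$. Let $z_j$ be the column at which it enters line $j$. For (i), cut the geodesic at that entrance. For (ii), cut it between columns $z$ and $z+1$ on line $j$. In both cases Step 2 bounds the first part and Step 1 bounds the second part.
\end{proof}

\section{Rates of convergence to the Airy sheet}\label{s:rate}

Let $T[m,n]$ be the passage time across an $m\times n$ array of Exp(1) weights, and put $\nu_{m,n}=(\sqrt m+\sqrt n)^2$. Recall that $T[m,n]$ has the law of the largest eigenvalue of a Laguerre ensemble with $\beta=2$. So \cite[Theorem 2]{LR10} gives, for $m\ge n\ge1$,
\begin{equation}\label{e:LR}
\begin{aligned}
\P\big(T[m,n]\ge\nu_{m,n}+a\sqrt m\,n^{-1/6}\big)&\le Ce^{-a/C}&&(1\le a\le\sqrt m),\\
\P\big(T[m,n]\le\nu_{m,n}-a\sqrt m\,n^{-1/6}\big)&\le Ce^{-\min(a^3,\,a^2n^{2/3})/C}&&(a\ge1).
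\end{aligned}
\end{equation}
We also need the following lemma, which we prove in Section \ref{s:mean}.

\begin{lemma}\label{l:mean}
Let $s_{m,n}=(\sqrt m+\sqrt n)^{4/3}(mn)^{-1/6}$. For large $n$, uniformly in $m\ge n$,
\[
\E\,T[m,n]=\nu_{m,n}+s_{m,n}\big(\mu+O(n^{-1/4})\big).
\]
\end{lemma}

We record two consequences. Suppose $\hat q-\hat p=(\xi,\tau)$, with $\tau$ large and $|\xi|\le\tau^{3/4}$. Expanding $\nu_{m,n}$ and $s_{m,n}$ gives
\begin{equation}\label{e:meanD}
\E D(p,q)=\mu\tau^{1/3}-\xi^2/\tau+O(\tau^{1/4})=\E\cl(\hat p;\hat q)+O(\tau^{1/4}).
\end{equation}
Next, $(T[m,K]-m)/\sqrt m$ converges in law to $M_K(0,1)$ as $m\to\infty$, by Donsker's theorem. It is bounded in $L^2$ by Doob's inequality. So $\E M_K(0,1)=2\sqrt K+K^{-1/6}(\mu+O(K^{-1/4}))$. By Brownian scaling,
\begin{equation}\label{e:meanB}
\E\cb_K(X,Y)=\mu-(X-Y)^2+O(K^{-1/12})\qquad\text{for }|X|,|Y|\le K^{1/12}.
\end{equation}

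Theorem \ref{t:rate} will follow from the next proposition.

\begin{proposition}\label{p:main}
For large $K$ and $K^4\le n\le K^5$ there is a coupling in which
\[
\E|\cs_n(X,Y)-\cb_K(X,Y)|\le CK^{-1/20}\qquad\text{for all }|X|,|Y|\le K^{1/12}.
\]
\end{proposition}

\subsection{The coupling}
We use the parameters \eqref{e:par}. Run the recursion \eqref{e:rec} on the columns $-n\le x\le2n$, with the given weights $\omega$. Take independent Exp($b$) inputs $I$, and independent Exp($1-b$) inputs $J$ on the left boundary.

Burke's property \cite[Lemma 4.1]{BCS} states that $\Psi$ preserves the product measure
\[
\mathrm{Exp}(b)\otimes\mathrm{Exp}(1-b)\otimes\mathrm{Exp}(1).
\]
Applying it at each step of \eqref{e:rec} shows two things.
\begin{itemize}
\item The variables $B_{x,j}$ are i.i.d.\ Exp($b$).
\item For each $x$, the variables $(J^j_{x-1,i})_{i,j}$ are i.i.d.\ Exp($1-b$), and they are independent of the weights $\omega$ in columns $x,x+1,\dots$
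\end{itemize}
Add independent Exp($b$) lines $B_{\cdot,j}$, $k<j\le K$, below line $k$, and extend $H$ to them. By the KMT theorem \cite{KMT}, couple the partial sums of $bB_{\cdot,j}-1$ with independent Brownian motions $W_j$. With overwhelming probability all the errors are at most $\log^2n$.

The coupling does not depend on $X$ and $Y$. By the second point, Proposition \ref{p:ineq} can be applied with any starting column, and each time $F_j(z)$ has the law of $\lambda_{j+1}(z,j)$. The lines $B$ are the same for all starting columns.

\subsection{Upper bounds}
Fix $X$ and $Y$. Renumber the columns so that the passage time in $\cs_n(X,Y)$ is $G(y)$. Then $|y-n|\le C\theta^{1/4}\sigma^2$. Put
\[
z_*=\lfloor m(\tfrac12;K)\rfloor=\big\lfloor n-K/(4d^2)\big\rfloor .
\]

\begin{lemma}\label{l:upper}
With overwhelming probability,
\[
G(y)\le H(z_*+1,K;y)+u(\tfrac12;z_*,K)+C\theta^{-0.15}\sigma .
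\]
\end{lemma}

\begin{proof}
Let $c_\pm=\frac12\pm M/\sigma$ and $c_y=\sqrt y/(\sqrt y+\sqrt n)$. Then
\[
m(c_y;0)=y,\qquad u(c_y;y,0)=\nu_{y,n},\qquad|c_y-\tfrac12|=o(M/\sigma).
\]
We will use the elementary inequality
\begin{equation}\label{e:CS}
\frac{\nu_{m,j}}b\le\frac mc+\frac j{b-c}\qquad(0<c<b),
\end{equation}
in which equality holds when $m=jc^2/(b-c)^2$.

We work on the event where the polynomially many instances of Proposition \ref{p:tail} used below hold, together with
\begin{align}
G(y)&\ge\nu_{y,n}-\theta^{0.01}\sigma,\label{e:E1}\\
H(z,j;y)&\le\frac{y-z+1}{c_y}+\frac j{b-c_y}+C\theta^{0.02}\sigma\qquad(1\le z\le y,\ 1\le j\le k).\label{e:E2}
\end{align}
This event has overwhelming probability. For \eqref{e:E1} this follows from \eqref{e:LR}. For \eqref{e:E2}, put $m=y-z+1$ and $a=\theta^{0.01}$. If $m\ge K$, then \eqref{e:LR} gives $bH\le\nu_{m,j'}$, where
\[
j'=(\sqrt j+aj^{-1/6})^2\le j+3a^2\theta,
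\]
and we apply \eqref{e:CS}. If $m<K$, then $H\le CK\le\sigma$ by monotonicity and \eqref{e:LR}.

For $j\le k$, the function $u(\cdot\,;z,j)$ has second derivative at least $16\vep n$ on $\ci$, by \eqref{e:der} and \eqref{e:t}. Since $\vep M^2=\theta^{0.06}$,
\begin{equation}\label{e:gain}
u(c_\pm;z,j)\le u(c_y;z,j)+(c_\pm-c_y)\,\partial_cu(c_\pm;z,j)-2\theta^{0.06}\sigma .
\end{equation}
Let $z_j$ be as in Proposition \ref{p:ineq}. We first show that $m(c_-;k)<z_k\le m(c_+;k)$.

\emph{The case $z_k\le m(c_-;k)$.} Let $z=\lfloor m(c_-;k)\rfloor$. Then $k<z<y$, so $z_j\le z<z_{j-1}$ for some $1\le j\le k$. We have $z\le m(c_-;j-1)$. So Proposition \ref{p:tail} applies to $F_{j-1}(z)$ with $c=c_-$. Moreover $\partial_cu(c_-;z,j-1)\ge0$, so the middle term of \eqref{e:gain} is at most $0$. Combining Proposition \ref{p:ineq}(ii), \eqref{e:E2} and \eqref{e:gain},
\[
G(y)\le\nu_{y,n}+\frac1{b-c_y}+C\theta^{0.02}\sigma-2\theta^{0.06}\sigma .
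\]
This contradicts \eqref{e:E1}.

\emph{The case $z_k>m(c_+;k)$.} We have $z_0=y\le m(c_+;0)$. So there is $j<k$ with
\[
m(c_+;j+1)<z_{j+1}\le z_j\le m(c_+;j).
\]
Proposition \ref{p:tail} applies to $F_j(z_j)$ with $c=c_+$. Also $0\le\partial_cu(c_+;z_j,j)\le(b-c_+)^{-2}$, so the middle term of \eqref{e:gain} is at most $CM\sigma/\theta^2\le\sigma$. Proposition \ref{p:ineq}(i), \eqref{e:E2} and \eqref{e:gain} again contradict \eqref{e:E1}.

\emph{The remaining case.} Write $z=z_k$. Then $z=m(c;k)$ for some $c\in[c_-,c_+]$. By \eqref{e:der}, this $c$ minimises the convex function $u(\cdot\,;z,k)$ on $\ci$. Since $t(c;z,k)\le C\vep n$, Proposition \ref{p:tail} gives
\begin{equation}\label{e:Fk}
F_k(z)\le u(c';z,k)+C\theta^{0.01}\vep^{1/3}\sigma\qquad\text{for every }c'\in\ci .
\end{equation}
We compare $F_k(z)$ with the passage time $H'$ in $B$ from column $z_*+1$ of line $K$ to column $z$ of line $k+1$. By \eqref{e:der} and \eqref{e:t},
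\[
\Big|z-z_*-\frac{K-k}{4d^2}\Big|\le(8+o(1))\,\vep n\,\frac M\sigma .
\]
The function $c'\mapsto(K-k)c'^2/(b-c')^2$ equals $(K-k)/(4d^2)$ at $c'=\frac12$, and its derivative on $\ci$ is $(8+o(1))\vep n$. So it takes the value $z-z_*$ at some $c'\in\ci$.

The rectangle of $H'$ has order $\vep\theta\sigma^2$ columns and order $\vep\theta^3$ rows. Its fluctuation scale in \eqref{e:LR} is therefore $\vep^{1/3}\sigma$. By \eqref{e:LR} and the equality case of \eqref{e:CS}, with overwhelming probability and for all such $z$ simultaneously,
\[
H'\ge\frac{z-z_*}{c'}+\frac{K-k}{b-c'}-C\theta^{0.01}\vep^{1/3}\sigma .
\]
Subtracting this from \eqref{e:Fk} gives
\[
F_k(z)\le H'+u(c';z_*,K)+C\theta^{0.01}\vep^{1/3}\sigma .
\]
By \eqref{e:der} and \eqref{e:t}, the function $u(\cdot\,;z_*,K)$ has derivative $O(1)$ at $\frac12$ and second derivative $O(nM/\theta)$ on $\ci$. Hence
\[
u(c';z_*,K)\le u(\tfrac12;z_*,K)+C\sigma M^3/\theta .
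\]
Both $M^3/\theta$ and $\theta^{0.01}\vep^{1/3}$ are at most $\theta^{-0.15}$. Finally, $H'+H(z,k;y)\le H(z_*+1,K;y)$ by concatenation. The lemma follows from Proposition \ref{p:ineq}(i) with $j=k$.
\end{proof}

We now rewrite Lemma \ref{l:upper} in terms of the sheets. Put
\[
m_*=\frac K{4d^2}=2^{2/3}\theta\sigma^2,\qquad m=y-z_*=m_*\Big(1+\frac{2(Y-X)}\theta\Big)+O(1),
\]
and abbreviate $H=H(z_*+1,K;y)$. Since $u(\frac12;z_*,K)=2z_*+2n-K/d$, the lemma says that
\[
2^{4/3}\sigma\,\cs_n(X,Y)\le H-2m-K/d+C\theta^{-0.15}\sigma .
\]
In the original numbering, $H$ runs between columns within $O(1)$ of
\[
n-m_*+m_*\cdot2X/\theta\qquad\text{and}\qquad n-m_*+m_*(1+2Y/\theta).
\]
Shift the Brownian motions by $n-m_*$ and rescale time by $m_*$. This does not depend on $X$ or $Y$. Define $M_K$ and $\cb_K$ from the resulting motions. With overwhelming probability,
\[
bH=m+\sqrt{m_*}\,M_K(2X/\theta,1+2Y/\theta)+O(K\log^2n).
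\]
Using $2b=1+2d$, $K/(2d)=\sqrt{m_*K}$ and $\sqrt{m_*}K^{-1/6}=2^{1/3}\sigma$, we obtain
\[
H-2m-K/d=\frac{2^{1/3}\sigma}b\,\cb_K(X,Y)+O(K\log^2n).
\]
Since $K/\sigma\le1/\theta$, we conclude that with overwhelming probability
\begin{equation}\label{e:onesided}
\cs_n(X,Y)\le\frac{\cb_K(X,Y)}{1+2d}+CK^{-1/20}.
\end{equation}

\subsection{Lower bounds}

\begin{proof}[Proof of Proposition \ref{p:main}]
The Gaussian Poincar\'e inequality and \eqref{e:meanB} give $\E|\cb_K(X,Y)|\le CK^{1/6}$. Since $d\le1/K$, the factor $1+2d$ in \eqref{e:onesided} can be dropped in expectation. Both sheets have second moments polynomial in $K$, so the exceptional event is negligible. Thus, at the point $(X,Y)$,
\[
\E(\cs_n-\cb_K)^+\le CK^{-1/20}.
\]
By \eqref{e:meanD} and \eqref{e:meanB}, $\E(\cb_K-\cs_n)=O(K^{-1/12})$. The proposition follows from
\[
\E|\cs_n-\cb_K|=\E(\cb_K-\cs_n)+2\,\E(\cs_n-\cb_K)^+ .\qedhere
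\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rate}]
Let $n_l=2^ln$ and $K_l=\lfloor n_l^{1/4}\rfloor$. Proposition \ref{p:main} couples $\cb_{K_l}$ with each of $\cs_{n_l}$ and $\cs_{n_{l+1}}$. Glue these couplings along their common marginals. This gives one coupling in which
\[
\E|\cs_n(x,y)-\cs_{n_L}(x,y)|\le C\sum_{l\ge0}K_l^{-1/20}\le CK_0^{-1/20}
\]
for all $L$ and all $|x|,|y|\le K_0^{1/12}$.

By \cite{DV21}, $\cs_{n_L}\to\cs$ in law. Take a subsequential limit of the joint law of $\cs_{n_L}$ and the weights defining $\cs_n$. By Fatou's lemma the bound passes to the limit, which proves (i). For (ii), take $n=K^4$ and apply Proposition \ref{p:main} once more.
\end{proof}

\section{The strong invariance principle}\label{s:sip}

Write $\mathcal R(x,s;y,t)=\cl(x,s;y,t)+(x-y)^2/(t-s)$. We use the following consequences of \cite[Corollary 10.7 and Proposition 10.5]{DOV}. For each fixed $\eta>0$ they hold with overwhelming probability in $N$.
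\begin{enumerate}[label=(L\arabic*)]
\item For all $x,y$ and all $|s|,|t|\le4$ with $t-s\ge1/N$,
\[
|\mathcal R(x,s;y,t)|\le N^\eta(t-s)^{1/3}\log^2(2+|x|+|y|).
\]
\item Fix $2\le A\le N$, $1/N\le g\le1$, $1/N\le\xi\le1$ and $1/N\le\tau\le(g/A)^3$. Let $v,v'\in[-A,A]^4$ both have $t-s\ge g$. If their space coordinates differ by at most $\xi$ and their time coordinates by at most $\tau$, then
\[
|\mathcal R(v)-\mathcal R(v')|\le N^\eta(\xi^{1/2}+\tau^{1/3}).
\]
\end{enumerate}
We apply these after dividing time by $N$, space by $N^{2/3}$ and height by $N^{1/3}$. We call these \emph{rescaled units}; the law of $\cl$ is unchanged. By \eqref{e:LR}, the following also holds with overwhelming probability.
\begin{enumerate}[label=(L\arabic*),start=3]
\item For all lattice points $p,q\in[-4N,4N]^2$ with $\hat q-\hat p=(\xi,\tau)$, $\tau\ge\sqrt N$ and $|\xi|\le\tau^{3/4}$,
\[
|D(p,q)+\xi^2/\tau|\le N^\eta\tau^{1/3}.
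\]
\end{enumerate}
We fix $\eta=10^{-7}$.

\subsection{The coupling}
Let $t_l=\operatorname{sign}(l)|l|^{1000}$ for $l\in\Z$. We call the intervals $[t_{l-1},t_l]$ \emph{blocks}.

In a block of length $n$, couple the weights in rows $t_{l-1}+1,\dots,t_l$ with an Airy sheet by Theorem \ref{t:rate}(i), after translating along the diagonal and rescaling. For the finitely many short blocks use any coupling. Extend the sheet to a landscape on the block by sampling from the conditional law.

Do this independently for all blocks, and join the landscapes by the composition law. The result is a directed landscape $\cl$ coupled with $\omega$. If $p_2$ and $q_2$ are the two ends of a long block of length $n$, and the space coordinates of $\hat p$ and $\hat q$ are at most $n^{2/3+1/50}$ in absolute value, then
\begin{equation}\label{e:block}
\E|D(p,q)-\cl(\hat p;\hat q)|\le Cn^{1/3-1/80}.
\end{equation}

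\subsection{Pointwise bounds}

\begin{proposition}\label{p:point}
Let $\gamma_1=10^{-4}$. For large $N$ and all $(p,q)\in\cp_N(\gamma_1)$,
\[
\E|D(p,q)-\cl(\hat p;\hat q)|\le N^{1/3-\gamma_1}.
\]
\end{proposition}

\begin{proof}
Let $g=N^{0.999}$. Divide $[p_2,q_2]$ at those $t_l\in[p_2+g,q_2-g]$ with $|t_l|\ge g$. This gives at most $CN^{0.001}$ pieces, each of length at least $N^{0.998}$. At most three of them are \emph{exceptional}, with lengths between $g$ and $Cg$. The others are blocks.

By the composition law, $\cl(\hat p;\hat q)$ is a sum over the pieces, for some optimal positions at the division times. We first locate these positions, working in rescaled units. The quantity $(x-y)^2/(t-s)$ for the whole interval is at most $4N^{3\gamma_1}$. Apply (L1) to a given piece and to the two stretches before and after it. This shows that all optimal positions are at most $N^{2\gamma_1}$ in absolute value. It also shows that the displacement over a piece of length $\tau$ is at most $N^{2\gamma_1}\sqrt\tau$.

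Next, round the intermediate positions to a fixed grid of lattice points with rescaled mesh of order $N^{-1/300}$. By (L2) and the displacement bound, the value of $\cl$ on each piece changes by at most
\[
C\big(N^{\eta-1/600}+N^{2\gamma_1+0.001-1/300}\big).
\]
The total change is at most $N^{-2\gamma_1}$.

We now return to lattice units and replace $\cl$ by $D$ on each piece. On an exceptional piece, (L1) and (L3) show that this costs at most
\[
CN^{2\eta}g^{1/3}\le N^{1/3-2\gamma_1}.
\]
On the blocks, the total cost is at most $\Xi$. Here $\Xi$ is the sum of $|D-\cl|$ over all the blocks and all pairs of grid points at their ends with space coordinates at most $2N^{2/3+2\gamma_1}$ in absolute value. These points lie in the range of \eqref{e:block}. So
\[
\E\,\Xi\le CN^{0.001}\cdot N^{2/300+4\gamma_1}\cdot N^{1/3-1/80}\le N^{1/3-2\gamma_1}.
\]
By super-additivity of $D$, we conclude that with overwhelming probability
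\[
\cl(\hat p;\hat q)\le D(p,q)+CN^{1/3-2\gamma_1}+\Xi .
\]
Second moments are polynomial in $N$, so $\E(\cl-D)^+\le CN^{1/3-2\gamma_1}$. By \eqref{e:meanD}, $\E(D-\cl)=O(N^{1/4})$. The claim follows from $\E|D-\cl|=\E(D-\cl)+2\E(\cl-D)^+$.
\end{proof}

\subsection{Uniform bounds}

\begin{proof}[Proof of Theorem \ref{t:sip}]
Let $\gamma_2=10^{-6}$ and $h=N^{-10\gamma_2}$. Consider the grid of lattice points $p$ with
\[
p_2\in\lfloor hN\rfloor\Z,\qquad p_1-p_2\in\lfloor(hN)^{2/3}\rfloor\Z,\qquad|p_2|\le2N,\qquad|p_1-p_2|\le2N^{2/3+\gamma_2}.
\]
There are at most $N^{36\gamma_2}$ pairs of grid points. Apply Proposition \ref{p:point} at scale $2N$, Markov's inequality and a union bound. With probability at least $1-CN^{38\gamma_2-\gamma_1}$, every pair of grid points in $\cp_{2N}(\gamma_1)$ satisfies
\begin{equation}\label{e:grid}
|D-\cl|\le N^{1/3-2\gamma_2}.
\end{equation}

Let $(p,q)\in\cp_N(\gamma_2)$. Choose grid points $p^-$ before $p$ and $p^+$ after $p$. We take their time distance from $p$ between $\lfloor hN\rfloor$ and $2hN$, and their space distance at most $(hN)^{2/3}$. Choose $q^\pm$ in the same way. By super-additivity,
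\[
D(p,p^+)+D(p^+,q^-)+D(q^-,q)\ \le\ D(p,q)\ \le\ D(p^-,q^+)-D(p^-,p)-D(q,q^+).
\]
By (L3), each of the four short terms is at least $-CN^\eta(hN)^{1/3}$. To the two long terms we apply \eqref{e:grid}.

It remains to move the endpoints in $\cl$. We use (L2) with $A=2N^{\gamma_2}$, $g=N^{-\gamma_2}/2$, $\xi=h^{2/3}$ and $\tau=2h$, and we bound the change in the parabola directly. This shows that $\cl(\hat p^+;\hat q^-)$ and $\cl(\hat p^-;\hat q^+)$ differ from $\cl(\hat p;\hat q)$ by at most
\[
CN^{1/3}\big(N^\eta h^{1/3}+N^{2\gamma_2}h^{2/3}+N^{4\gamma_2}h\big)\le N^{1/3-2\gamma_2}.
\]
Hence, for large $N$,
\[
\P\Big(\max_{\cp_N(\gamma_2)}|D-\cl|>N^{1/3-\gamma_2}\Big)\le N^{-\gamma_2}.
\]

Take $\gamma=\gamma_2/2$. For $N/2\le N'\le N$ and $N$ large, we have $\cp_{N'}(\gamma)\subset\cp_N(\gamma_2)$ and $N^{1/3-\gamma_2}\le N'^{\,1/3-\gamma}$. Summing over the powers of two $N\ge N_0$ completes the proof.
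\end{proof}

\section{The LILs}\label{s:lil}

\begin{proof}[Proof of Corollary \ref{c:diag}]
Apply Theorem \ref{t:sip} with $p=(0,-1)$, $q=(n,n)$ and $N=n$. Then $2^{4/3}D(p,q)=T_n-4n-2$. By (L2) and the Borel-Cantelli lemma, almost surely
\[
\sup_{n\le t\le n+1}|\cl(\hat p;\hat q)-\cl(0,0;0,t)|=O(n^\eta).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:strassen}]
For $a,\lambda>0$ and $e\in C(\R^4_\uparrow)$, put
\[
\Theta_{a,\lambda}e(x,s;y,t)=\lambda a^{-1/3}\,e\big(a^{2/3}\lambda^{-1/2}x,\,as;\ a^{2/3}\lambda^{-1/2}y,\,at\big).
\]
This is a jointly continuous group action. Let $\cl^{(n)}=\Theta_{n,\ell_n^{-2/3}}\cl$. By Theorem \ref{t:sip}, (L2) and the Borel-Cantelli lemma, almost surely $e_n-\cl^{(n)}\to0$ uniformly on compact sets. So it suffices to prove the theorem for $\cl^{(n)}$.

By scale invariance, $\cl^{(n)}$ has the law of \eqref{e:Leps} with $\vep=\ell_n^{-2/3}$. It therefore satisfies the large deviation principle at speed $\ell_n$. The set $\ck=\{I\le1\}$ is compact.

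\emph{Upper bound.} Let $U\supset\ck$ be open. By compactness there are an open set $U'\supset\ck$ and $\rho>1$ such that $\Theta_{a,\lambda}U'\subset U$ for all $a,\lambda\in[\rho^{-1},\rho]$. Since $I$ is good, its infimum outside $U'$ exceeds $1$. So $\P(\cl^{(\rho^j)}\notin U')\le j^{-1-\delta}$ for some $\delta>0$ and all large $j$.

By the Borel-Cantelli lemma, $\cl^{(\rho^j)}\in U'$ for all large $j$. Hence $\cl^{(n)}\in U$ for all large $n$. Thus almost surely the sequence is relatively compact in $C(\R^4_\uparrow)$, and all its limit points lie in $\ck$.

\emph{Lower bound.} Let $I(e)<1$, let $A\subset\{0<s<t\}$ be compact, and let $\delta>0$. For a large integer $\rho$, the events
\[
\Big\{\sup_A|\cl^{(\rho^j)}-e|<\delta\Big\},\qquad j\ge1,
\]
depend on disjoint time intervals, so they are independent. Their probabilities are at least $1/j$ for large $j$. So almost surely infinitely many of them occur.

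Exhausting $\{0<s<t\}$ by compact sets and letting $\delta\to0$, we find a subsequence converging to $e$ on $\{0<s<t\}$. By the upper bound, a further subsequence converges in $C(\R^4_\uparrow)$. By continuity, its limit agrees with $e$ on $\{0\le s<t\}$.

Finally, $\Theta_{1,\lambda}\cl_\vep=\cl_{\lambda\vep}$. So uniqueness of rate functions gives $I(\Theta_{1,\lambda}e)=\lambda^{3/2}I(e)$, and $\{I<1\}$ is dense in $\ck$. Apply the previous argument to a countable dense subset of $\{I<1\}$. Since the set of limit points is closed, this completes the proof.
\end{proof}

\section{Expected passage times in LPP}\label{s:mean}

The argument in this section is standard; compare \cite{BBP,EK}. We include it because we need uniformity both in the aspect ratio and in the left tail.

\begin{proof}[Proof of Lemma \ref{l:mean}]
Write $\nu=\nu_{m,n}$ and $s=s_{m,n}$. Put $a=\sqrt m/(\sqrt m+\sqrt n)\in[\frac12,1)$ and
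\[
f(w)=m\log w-n\log(1-w)-\nu w .
\]
Then
\[
f'(w)=\frac{\nu(w-a)^2}{w(1-w)},\qquad s^3=\frac\nu{a(1-a)},\qquad s(1-a)=\Big(\frac na\Big)^{1/3}.
\]
In the variable $\zeta=s(w-a)$ we therefore have, for $|\zeta|\le\log n$,
\begin{equation}\label{e:cubic}
f(w)-f(a)=\zeta^3/3+O(n^{-1/3}\log^4n).
\end{equation}

Let $\xi=(T[m,n]-\nu)/s$. By \eqref{e:kernel} with $j=0$, $\P(\xi\le x)$ is the Fredholm determinant $\det(1-\mathsf A)$ on $L^2(x,\infty)$. The kernel is $\mathsf A(y,y')=\int_0^\infty A_+(y+r)A_-(y'+r)\,dr$, where
\[
A_\pm(y)=\frac{\mp1}{2\pi i}\oint e^{\pm(f(w)-f(a)-y\zeta)}\,d\zeta .
\]
For $A_+$ we use the circle centred at $1$ through $w_+=a+1/s$. For $A_-$ we use the circle centred at $0$ through $w_-=a-1/s$. On each circle put $r=|\Re w-w_\pm|$.

On the first circle, $|w|^2=w_+^2+2r$ and $r=|w-w_+|^2/(2(1-w_+))$. Hence
\[
\Re f(w)-f(w_+)\le(m/w_+^2-\nu)\,r\le-|\zeta-1|^2/C .
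\]
On the second circle, $|1-w|^2=(1-w_-)^2+2r$ and $r=|w-w_-|^2/(2w_-)$. Hence
\[
\Re f(w)-f(w_-)\ge\big(\nu-n/(1-w_-)^2\big)r\ge|\zeta+1|^2/C .
\]
On both circles, $0\le\pm\Re\zeta-1=sr\le Cn^{-1/3}|\zeta\mp1|^2$. So for $y\ge-\sqrt{\log n}$, the integrand of $A_\pm$ is bounded by $Ce^{-y}e^{-|\zeta\mp1|^2/C}$.

We may therefore restrict the integrals to $|\zeta|\le\log n$ and use \eqref{e:cubic}. We then complete the contours by vertical half-lines, on which the Airy integrand has Gaussian decay. This gives
\[
|A_\pm(y)-\Ai(y)|\le n^{-0.3}e^{-y}\qquad\text{for }y\ge-\sqrt{\log n}.
\]

The Hankel operator with kernel $\Ai(y+r)$, for $y>x$ and $r>0$, has squared Hilbert-Schmidt norm at most $C(1+x_-^{3/2})$. For trace class operators \cite{Si},
\[
|\det(1-\mathsf A)-\det(1-\mathsf A')|\le\|\mathsf A-\mathsf A'\|_1\,e^{1+\|\mathsf A\|_1+\|\mathsf A'\|_1}.
\]
Let $F_2$ be the GUE Tracy-Widom distribution function. The last three bounds give
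\[
|\P(\xi\le x)-F_2(x)|\le n^{-0.3}e^{-x}e^{C(\log n)^{3/4}}\le n^{-0.27}e^{-x}\qquad\text{for }x\ge-\sqrt{\log n}.
\]
The integral of the right side over this range is $O(n^{-1/4})$.

On $x<-\sqrt{\log n}$, both distribution functions have integrals smaller than every negative power of $n$. This follows from the second bound in \eqref{e:LR}, which passes to $F_2$ in the limit. Since $\E\xi-\mu=\int(F_2(x)-\P(\xi\le x))\,dx$, the lemma follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BBP} J. Baik, G. Ben Arous and S. P\'ech\'e. Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices. \emph{Ann. Probab.} 33 (2005).
\bibitem{BS} J. Baik and T. Suidan. A GUE central limit theorem and universality of directed first and last passage site percolation. \emph{Int. Math. Res. Not.} (2005).
\bibitem{BCS} M. Bal\'azs, E. Cator and T. Sepp\"al\"ainen. Cube root fluctuations for the corner growth model associated to the exclusion process. \emph{Electron. J. Probab.} 11 (2006).
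\bibitem{B26} J. Baslingker. Optimal upper tail estimates for the edge eigenvalues of $\beta$-ensembles. arXiv:2610.11239.
\bibitem{BBBK} J. Baslingker, R. Basu, S. Bhattacharjee and M. Krishnapur. Optimal tail estimates in $\beta$-ensembles and applications to last passage percolation. \emph{Probab. Math. Phys.} 6 (2025). arXiv:2405.12215.
\bibitem{BGHK} R. Basu, S. Ganguly, M. Hegde and M. Krishnapur. Lower deviations in $\beta$-ensembles and law of iterated logarithm in last passage percolation. \emph{Israel J. Math.} 242 (2021).
\bibitem{BM} T. Bodineau and J. Martin. A universality property for last-passage percolation paths close to the axis. \emph{Electron. Commun. Probab.} 10 (2005).
\bibitem{BP} A. Borodin and S. P\'ech\'e. Airy kernel with two sets of parameters in directed percolation and random matrix theory. \emph{J. Stat. Phys.} 132 (2008).
\bibitem{CFP} I. Corwin, P. L. Ferrari and S. P\'ech\'e. Universality of slow decorrelation in KPZ growth. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 48 (2012).
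\bibitem{DDV} S. Das, D. Dauvergne and B. Vir\'ag. Upper tail large deviations of the directed landscape. arXiv:2405.14924.
\bibitem{DGL} S. Das, P. Ghosal and Y. Lin. Long and short time laws of iterated logarithms for the KPZ fixed point. arXiv:2207.04162.
\bibitem{DOV} D. Dauvergne, J. Ortmann and B. Vir\'ag. The directed landscape. \emph{Acta Math.} 229 (2022).
\bibitem{DV21} D. Dauvergne and B. Vir\'ag. The scaling limit of the longest increasing subsequence. arXiv:2104.08223.
\bibitem{DV24} D. Dauvergne and B. Vir\'ag. The directed landscape from Brownian motion. arXiv:2405.00194.
\bibitem{DZ24} D. Dauvergne and L. Zhang. Characterization of the directed landscape from the KPZ fixed point. arXiv:2412.13032.
\bibitem{DW} A. B. Dieker and J. Warren. On the largest-eigenvalue process for generalized Wishart random matrices. \emph{ALEA} 6 (2009).
\bibitem{EK} N. El Karoui. A rate of convergence result for the largest eigenvalue of complex white Wishart matrices. \emph{Ann. Probab.} 34 (2006).
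\bibitem{FS} W.-T. Fan and T. Sepp\"al\"ainen. Joint distribution of Busemann functions in the exactly solvable corner growth model. \emph{Probab. Math. Phys.} 1 (2020).
\bibitem{J00} K. Johansson. Shape fluctuations and random matrices. \emph{Comm. Math. Phys.} 209 (2000).
\bibitem{JM} I. M. Johnstone and Z. Ma. Fast approach to the Tracy-Widom law at the edge of GOE and GUE. \emph{Ann. Appl. Probab.} 22 (2012).
\bibitem{KMT} J. Koml\'os, P. Major and G. Tusn\'ady. An approximation of partial sums of independent RV's, and the sample DF. I, II. \emph{Z. Wahrsch. Verw. Gebiete} 32 (1975) and 34 (1976).
\bibitem{L18} M. Ledoux. A law of the iterated logarithm for directed last passage percolation. \emph{J. Theoret. Probab.} 31 (2018).
\bibitem{LR10} M. Ledoux and B. Rider. Small deviations for beta ensembles. \emph{Electron. J. Probab.} 15 (2010).
\bibitem{NY} M. Noumi and Y. Yamada. Tropical Robinson-Schensted-Knuth correspondence and birational Weyl group actions. \emph{Adv. Stud. Pure Math.} 40 (2004).
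\bibitem{Si} B. Simon. \emph{Trace Ideals and Their Applications}, second edition. Amer. Math. Soc., 2005.
\bibitem{S64} V. Strassen. An invariance principle for the law of the iterated logarithm. \emph{Z. Wahrsch. Verw. Gebiete} 3 (1964).
\end{thebibliography}

\end{document}
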